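\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\bt}{\mathbf t}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\artanh}{artanh}
\title{Dubrovin's conjecture for Fano quotients of vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
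\begin{abstract}
We prove Gamma conjecture II, the precise form of Dubrovin's conjecture, for Fano quotients of a vector space by a connected reductive group, under the usual hypotheses of the Abelian/non-Abelian correspondence. This includes all Fano quiver flag varieties and all coprime Kronecker moduli spaces. The exceptional collection is obtained by mutating along the critical values of the Gu--Sharpe mirror. The main step is to show, using category $\cO$ and a maximum principle, that the outcome does not depend on the path. We also prove the Sanda--Shamoto conjecture for the small quantum connection of these varieties.
\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be a connected reductive group with maximal torus $T$, acting on a complex vector space $V$, and take $\det V$ as the stability condition. Assume that $G$ and $T$ act freely on their non-empty semistable loci, and that the abelianisation $X_T=V/\!\!/T$ is projective. Then $X=V/\!\!/G$ is a Fano manifold, which we call a \emph{Fano linear quotient}. Examples are the Fano quiver flag varieties \cite{Craw,GK}, among them all type A flag varieties, and the moduli spaces of representations of acyclic quivers whose dimension vector is coprime for the canonical stability condition \cite{FRS}.

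Gu and Kalashnikov \cite{GK} show that the critical locus of the Gu--Sharpe mirror \cite{GS} computes the quantum cohomology ring of a Fano quiver flag variety. A mirror should also see the derived category. Dubrovin \cite{Dub} predicted that the Stokes data of the quantum connection come from a full exceptional collection, and Gamma conjecture II of Galkin--Golyshev--Iritani \cite{GGI} makes this precise. Our main result is as follows; see Theorem \ref{thm:big} for details.

\begin{thm}
Let $X$ be a Fano linear quotient. The big quantum cohomology of $X$ converges near $H^2(X)$ and is generically semisimple, and Gamma conjecture II holds for $X$. Thus there is a full exceptional collection $E_1,\dots,E_N$ in $D^b(X)$ such that the Stokes matrix is $(\chi(E_i,E_j))$ and the central connection matrix is given by the classes $\widehat\Gamma_X\operatorname{Ch}(E_j)$.
\end{thm}

Convergence, semisimplicity and the existence of a full exceptional collection are hypotheses in \cite{GGI}; here they are part of the conclusion. Small quantum cohomology need not be semisimple, and for it we prove the conjecture of Sanda--Shamoto \cite{SS}.

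\begin{thm}[see Theorem \ref{thm:small}]
At every admissible point of $H^2(X)$, the Stokes decomposition of the small quantum connection is induced, through the Gamma class, by a partition of a full exceptional collection into consecutive blocks.
\end{thm}

Gamma conjecture II is known for Grassmannians \cite{GGI,CDG}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK}, del Pezzo surfaces \cite{HKLS} and Milnor hypersurfaces \cite{HKLSo}. Convergence and semisimplicity for $G/P$ are proved in \cite{LLYZ}. Exceptional collections have been constructed on quiver flag varieties \cite{Craw}, on certain quotients by groups of rank two \cite{HLK}, and on one Kronecker moduli space \cite{MM}, for which the qualitative part of Dubrovin's conjecture is checked in \cite{Meng}.

We add a quadratic term to the mirror, as in Witten's non-Abelian localisation \cite{Wit}. At one end of the parameter space its critical points then correspond to the irreducible representations of $G$, which give an exceptional collection on the stack $[V/G]$. We mutate this collection as the parameter moves to the other end, where finitely many critical points become those of the Gu--Sharpe mirror. The difficulty is to show that all the other objects end up supported on the unstable locus, which $K$-theory cannot detect. We replace representations of $G$ by category $\cO$. This provides an extra parameter that breaks the Weyl symmetry, and when it is large the mutations can be followed by hand. An argument of Hartogs type then shows that the collection is independent of the path everywhere.

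\paragraph{\emph{Plan of the paper}}
We begin with the mirror and its critical points. In \S\ref{sec:transport} we set up the transport of exceptional collections and state the path-independence theorem. We use it in \S\ref{sec:collection} to construct the collection on $X$, and in \S\ref{sec:gamma} to prove the two theorems above. The last section contains the proof of path-independence.

\section{The Gu--Sharpe mirror and its vacua}
In this section we recall the mirror theorem in the form that we need, and introduce the quadratic term.

\subsection{Flat sections}
We follow the conventions of \cite{GGI}. For $E\in D^b(X)$, the quantum connection at $\bt\in H^*(X)$ has the flat section
\[s_E(\bt,z)=(2\pi)^{-\dim X/2}\,\mathsf L(\bt,z)z^{-\mathrm{Gr}}z^{c_1}\big(\widehat\Gamma_X\operatorname{Ch}(E)\big).\]
Here $\mathsf L$ is the fundamental solution, $\mathrm{Gr}$ is the grading operator and $\operatorname{Ch}=\sum(2\pi i)^k\operatorname{ch}_k$. We have $(s_E(e^{-\pi i}z),s_F(z))=\chi(E,F)$.

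Call $\bt$ \emph{admissible} if distinct eigenvalues of Euler multiplication have distinct imaginary parts. Let $A_w$ be the space of flat sections $s$ such that $e^{w/z}s$ has moderate growth as $z\to0$ in some sector $|\arg z|<\pi/2+\delta$. If the eigenvalues are simple, each $A_w$ is spanned by a section $y_w$ asymptotic to $e^{-w/z}$ times a normalised idempotent. Gamma conjecture II says that the $y_w$ are the $s_E$ of a full exceptional collection. It is enough to check this at one point of a connected domain of convergence \cite[Remark 4.6.3]{GGI}.

\begin{rem}\label{rem:PL}
By Phragm\'en--Lindel\"of, if $0\ne s\in A_w$ then $e^{w/z}s$ decays exponentially along no ray of the sector. So if sections $s_j\in A_{w_j}$ form a basis, and distinct $w_j$ have distinct imaginary parts, then the $e^{-w_j/z}$ are the exponential factors of the connection. In particular the $w_j$ are the eigenvalues, with multiplicity.
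\end{rem}

\subsection{The mirror theorem}
Let $\ft$ be the Lie algebra of $T$, $\Lambda$ the weight lattice and $W$ the Weyl group. Let $\omega$ be the product and $\rho$ half the sum of the positive roots $\alpha$. Let $\chi_1,\dots,\chi_n$ be the weights of $V$, and $\kappa=\sum\chi_i$. Since $T$ acts freely,
\begin{equation}\label{eq:generic}
\text{any set of weights whose cone contains $\kappa$ spans $\Lambda$.}
\end{equation}
Put $\pi(v)=\sum v_i\chi_i$ and $f(v)=\sum e^{v_i}$ on $Y=\CC^n/2\pi i\ker(\ZZ^n\to\Lambda)$. The fibres of $\pi:Y\to\ft^*$ are tori, on which $f$ is the Hori--Vafa mirror of $X_T$. By \eqref{eq:generic} the exponents on each proper face of its Newton polytope are affinely independent, so $f$ is non-degenerate on every fibre. The groups $H_{\dim X_T}(\pi^{-1}(s),\Re f\gg0)$ therefore form a trivial local system $H(f)$.

For $\mu\in\Lambda+\rho$, choose $k\in\ZZ^n$ with $\pi(k)=\mu-\rho$ and let $C_\mu=\RR^n+2\pi ik$. The fibres of $C_\mu$ define a class $\Gamma_\mu\in H(f)$. For $E\in K[V/G]=\ZZ[\Lambda]^W$, write $E\cdot\sum_w(-1)^we^{w\rho}=\sum c_\mu e^\mu$ and put $\Gamma(E)=\sum c_\mu\Gamma_\mu$. The next statement combines known results; compare \cite{GW}.

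\begin{prop}\label{prop:mirror}
Fix $t\in(\ft^*)^W$, and let $F\in\CC[\ft]^W$ be a formal variable. There are formal series $\bt(F)\in H^*(X)$ and $a_P(F,z)\in H^*(X)[z]$, for $P\in\CC[\ft]^W$, such that
\[\big(P\omega\,e^{F/z}\big)(-z\partial_s)\int_{\Gamma(E)}e^{-f/z}\frac{dv}{d\pi}\bigg|_{s=t-2\pi i\rho}
=C_0\,z^{\dim X_T/2}\big(s_E(\bt(F),z),a_P(F,z)\big)\]
with $C_0\neq0$. Here $\bt(0)-t\in H^0(X)$, and $\bt$ is a submersion at $0$. If $P$ runs through lifts of a homogeneous basis of $H^*(X)$, the $a_P(0,z)$ are a basis over $\CC[z]$.
\end{prop}
\begin{proof}
By \cite{Webb}, the big $I$-function of \cite{CK} is the sum over cocharacters
\[\mathbb I=e^{t/z}\sum_d(-1)^{2\rho(d)}e^{t(d)}e^{-F(x+dz)/z}\,\frac{\omega(x+dz)}{\omega(x)}\prod_i\frac{\prod_{k\le0}(\chi_i(x)+kz)}{\prod_{k\le\chi_i(d)}(\chi_i(x)+kz)},\]
where $x$ stands for the Chern roots. Localisation on graph spaces \cite[\S4]{CK}, which needs no torus action on $X$, gives $\mathbb I=\mathbb S(a)$ with $a$ free of negative powers of $z$. Here $\mathbb S$ is the unitary operator of two-point quasimap invariants with light markings.

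Allow ordinary insertions in $\mathbb S$ as well. The localisation proving unitarity, with one more marking placed over $0$, shows that each $\mathbb S^{-1}z\partial\mathbb S$ is independent of $z$. These operators commute, and those for ordinary directions carry $1$ to a basis. So every light derivative is a combination of ordinary ones, and $\mathbb S$ is pulled back from $F=0$. By wall-crossing \cite{Zhou} it is therefore $\mathsf L(\bt(F),z)^{-1}$, and $-z\partial_P\mathbb I=\mathsf L^{-1}a_P(F,-z)$. The last assertions follow from homogeneity, as effective classes have positive degree.

By \cite[Theorem 4.14]{Ir}, the integral over $\Gamma_\mu$ is
\[\int_{X_T}\widehat\Gamma_{X_T}\sum_de^{-(t-2\pi i\mu)(x-d)}z^{\kappa(x-d)}\prod_i\frac{\Gamma(\chi_i(x-d))}{\Gamma(\chi_i(x))}.\]
Summing with coefficients $c_\mu$ produces $(-1)^{2\rho(d)}\operatorname{Ch}(E)\prod_{\alpha>0}2i\sin\pi\alpha$. Now $\widehat\Gamma_{X_T}\prod\sin\pi\alpha$ is a constant times $\omega\widehat\Gamma_X$, and Martin's formula \cite{Mar} turns $\int_{X_T}\omega^2$ into a multiple of $\int_X$.
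\end{proof}

\subsection{The quadratic term}
Replacing $(V,G)$ by $(V\oplus\CC,G\times\CC^*)$ if necessary, assume $\dim T\ge2$. As $X_T$ is projective, there is a central cocharacter $e$ with all $\chi_i(e)>0$. Put $\deg\nu=\nu(e)$. Write $x\in\ft$ as $x_0e+x'$ with $\kappa(x')=0$, and also as $\sigma-i\xi$ with $\sigma,\xi$ real. Fix a $W$-invariant inner product and, for small $\epsilon>0$, put
\[Q(x)=x_0^2+\langle x',x'\rangle/\epsilon.\]
We also write $Q:\ft\to\ft^*$ for the associated map, and $Q^{-1}$ for the dual form.

Call a real unit vector $m\in\ker\kappa$ \emph{generic} if it is regular dominant, no non-zero element of $\Lambda$ vanishes on both $e$ and $m$, and $\chi_i(m)/\chi_i(e)$ takes different values on non-proportional weights. Fix such an $m$, and a $W$-invariant linear form $t^\circ$. Our parameters are
\[t(x)=\tau x_0+\lambda\langle m,x'\rangle/\epsilon+t^\circ(x'),\qquad(\tau,\lambda)\in\CC^2.\]
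The \emph{axis} $\lambda=0$ is $W$-invariant. Let
\[\cW_t=f+\tfrac12Q^{-1}(t-2\pi i\rho-\pi):Y\to\CC.\]
Setting $e^{v_i}=\chi_i(x)$ identifies its critical points with the solutions of
\begin{equation}\label{eq:vac}
Qx+\sum\chi_i\Log\chi_i(x)=t-2\pi i\mu,\qquad\mu\in\Lambda+\rho.
\end{equation}
We call these \emph{vacua}. The \emph{value} of a vacuum is $u=-\cW_t=-\frac12Q(x)-\kappa(x)$, and $du=-dt(x)$. Its \emph{level} is $\ell=\Re u$ and its \emph{height} is $h=\Im u$.

\begin{eg}
For the Grassmannian of $k$-planes in $\CC^p$, equation \eqref{eq:vac} on the axis and without the term $Qx$ reads $x_a^p=(-1)^{k-1}q$. Its free $W$-orbits are the $\binom pk$ critical points of the Gu--Sharpe mirror. For a quiver flag variety one obtains the relations of \cite{GK}.
\end{eg}

\begin{lem}\label{lem:apriori}
Every vacuum has $|x|\le C(1+|\Re t|+\max(\ell,0)^{1/2})$. The vacua of level at most $c$ over a compact set of parameters form a compact set. If $L$ is large, $|\Re\lambda|\le3L$ and $|x|\le L^2$, then
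\begin{equation}\label{eq:sigma}
\sigma'=(\Re\lambda)m+O(\epsilon D),\qquad\sigma_0=O(D),\qquad D:=L+|\Re\tau|,
\end{equation}
with constants independent of $\epsilon$.
\end{lem}
\begin{proof}
Put $y=\Re t-Q\sigma=\sum\chi_i\log|\chi_i(x)|$. Then $y(\sigma)=O(1+|x|\log(2+|x|))$. The first claim follows from $Q(\sigma)=\Re t(\sigma)-y(\sigma)$ and $Q(\xi)=2\ell+Q(\sigma)+2\kappa(\sigma)$. Next,
\begin{equation}\label{eq:central}
\sum\chi_i(e)\log|\chi_i(x)|=\Re\tau-\sigma_0
\end{equation}
bounds each logarithm from below, which gives compactness. If some $|\chi_i(x)|<1$, then $\sigma_0=O(1+|\sigma'|)$. So all the logarithms are $O(D+|\sigma'|)$, and \eqref{eq:sigma} follows from \eqref{eq:vac}.
\end{proof}

The vacua thus form a branched covering, finite below each level, along which paths can be lifted. Keep $\lambda$ bounded and let $\Re\tau\to+\infty$. Levels stay $O(|\tau|^2)$, and \eqref{eq:sigma} and \eqref{eq:central} force all $\chi_i(\sigma)$ to be large. There the left side of \eqref{eq:vac} is a small perturbation of $Q$. So there is one vacuum $x_\mu$ for each $\mu$, it is non-degenerate, and its level tends to $-\infty$. The gradient of $u_\mu-u_\nu$ tends to $2\pi i((\mu-\nu)(e),(\mu-\nu)(m))\ne0$. Hence for general $(\tau,\lambda)$ all vacua are non-degenerate with distinct values. A \emph{collision} is a triple $(\tau,\lambda,u)$ at which this fails.

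\section{Transport of exceptional collections}\label{sec:transport}
In this section we attach exceptional objects to vacua, first in an auxiliary category and then on $[V/G]$.

\subsection{Markings}
Let $\cC$ be a triangulated category with a dg enhancement and finite-dimensional $\Hom^*$. Objects are taken up to shift, and $\langle\ \rangle$ denotes the thick subcategory generated.

A \emph{marking} of a finite set $S\subset\CC$ with distinct heights is an exceptional collection $(E_u)_{u\in S}$ ordered by height, so that $\Hom^*(E_u,E_v)=0$ if $\Im u>\Im v$. When the points move and two heights cross, we mutate the object of higher level through the object of lower level. By the braid relations \cite{Bon}, markings form a covering of the space of all configurations.

An object is only ever changed by objects of lower level. So markings can be truncated, and they make sense for sets that are finite below each level. Put $F_c=\langle E_u:\Re u\le c\rangle$. The \emph{level} of an object is the least $c$ for which it lies in $F_c$. It varies continuously under transport, and always equals the level of some point of $S$. A \emph{field} is a continuous choice of marking of the values of the vacua, away from collisions.

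\begin{lem}\label{lem:criterion}
Let $(G_u)_{u\in S}$ be objects. Suppose that for each $c$ the $G_u$ of level $c$, ordered by height, form an exceptional collection in $\cC/\langle G_v:\Re v<c\rangle$. Then there is a unique marking with $E_u\cong G_u$ in these quotients. At nearby configurations, $F_c$ is generated by the $G_u$ whose points have level at most $c$.
\end{lem}
\begin{proof}
As in \cite{Bez}, take the $G_u$ in order of level, and mutate each through the objects of strictly lower level so that it fits at its height. Near $S$, heights cross only for points of different levels.
\end{proof}

We check the hypothesis with \emph{chains}, meaning sequences of objects with non-zero $\Hom^*$ from each to the next. By Drinfeld's description of the quotient \cite{Dr}, passing to $\cC/\langle G_v\rangle$ does not change $\Hom^*(E,E')$ unless there is a chain from $E$ to $E'$ through the $G_v$.

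\subsection{Category $\cO$}
Let $R=\CC[V]$. For $\mu\in\Lambda+\rho$, let $M_\mu$ be the Verma module of highest weight $\mu-\rho$, and put
\[\Delta(\mu)=R\otimes M_\mu,\qquad\nabla(\mu)=R\otimes M_\mu^\vee.\]
From now on, $\cC$ is the category generated by the $\Delta(\mu)$ in the derived category of $(\fg,T)$-equivariant $R$-modules, and $\cD=D^b[V/G]$. For a $B$-stable subspace $Z\subset V$ put $\Delta_Z(\mu)=U(\fg)\otimes_{U(\mathfrak b)}(\CC[Z]\otimes\CC_{\mu-\rho})$. We need three facts.

(O1) We have $\Hom^*(\Delta(\mu),N)=H^*(\mathfrak n,N)_{\mu-\rho}$. So $\Hom^*(\Delta(\mu),\Delta(\nu))\ne0$ implies $\nu-\mu\in\NN\{\chi_i,\alpha\}$, and also $\nu\in W\mu$ if the degrees agree. The same holds for $\nabla$, with $-\alpha$ in place of $\alpha$. The Euler form is $\chi(\Delta(\mu),\Delta(\nu))=\#\{k\in\NN^n:\pi(k)=\nu-\mu\}$.

(O2) There is an autoequivalence $\Theta$ of $\cC$ with $\Theta\Delta(\mu)=\nabla(w_0\mu)$. Indeed, for a simple root $\alpha$ with lowering operator $f_\alpha$, the derived twisting functor is the cone of $N\to N[f_\alpha^{-1}]$, twisted by a lift of $s_\alpha$. This makes sense for $R$-modules and commutes with $R\otimes-$. It is an autoequivalence of $D^b(\cO)$, hence of $\cC$ by adjunction. The composite for $w_0$ sends $M_\mu$ to $M_{w_0\mu}^\vee$. See \cite{AL,AS}, and \cite[\S4]{MS} for singular blocks.

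(O3) The forgetful functor $I:\cD\to\cC$ has a left adjoint $J$, which up to shift is also a right adjoint. These are the derived Bernstein and Zuckerman functors. They are computed by the $R$-linear $(\fg,T)$-homology and cohomology complexes of $N\otimes\CC[G]$, which differ by a shift \cite{KV}. The adjunctions are checked on the $\Delta(\mu)$, where they are the classical ones. By adjunction, $J\Delta_Z(\mu)$ is the push-forward of a line bundle along $G\times_BZ\to V$. In particular $J\Delta(\mu)$ vanishes for singular $\mu$. Otherwise it is $R\otimes U$, where $U$ is irreducible with highest weight in $W\mu-\rho$.

\begin{thm}\label{thm:field}
Let $\sigma^*=be+m$, with $b$ real, $m$ generic and all $\chi_i(\sigma^*)\ne0$. If $\epsilon$ is small enough, then for $|\arg\lambda|<\pi/4$, outside a countable set, there is a field in $\cC$ on the whole $\tau$-plane. It is continuous in $\lambda$ and has the following properties.
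\begin{enumerate}
\item For bounded $\lambda$ and $\Re\tau\gg0$, each $x_\mu$ of negative level is marked by $\Delta(\mu)$.
\item Adding $2\pi i\kappa(e)$ to $\tau$ tensors the marking with $\det V$.
\item Let $Z$ be the sum of the weight spaces with $\chi_i(\sigma^*)>0$. At $(\tau,\lambda)=(bL,L)+O(1)$, each $\Delta_Z(\mu)$ has level $-\frac12Q(\sigma^*)L^2+O(L\log L)$ as $L\to\infty$.
\end{enumerate}
\end{thm}

We postpone the proof to \S\ref{sec:proof}.

\subsection{Descent to the axis}
At a general point of the axis all vacua are non-degenerate, and values that coincide do so identically. Let $\cC_u$ be generated by the objects whose values tend to $u$ as $\lambda\to0$. These subcategories are single-valued in $\tau$, and are transported by mutation of blocks.

\begin{prop}\label{prop:descent}
The categories $\cD_u=\langle J\cC_u\rangle$ are semiorthogonal, satisfy $I\cD_u\subset\cC_u$, and are transported by mutation of blocks. Each is generated by mutually orthogonal exceptional objects $E_x$, one for each free $W$-orbit of vacua of value $u$.
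\end{prop}
\begin{proof}
For $\Re\tau\gg0$ this holds with $E_{x_\mu}=J\Delta(\mu)$, by (O3) and the BGG resolution; identically equal values have weights of equal degree. The inclusions $I\cD_u\subset\cC_u$ and $J\cC_u\subset\cD_u$, with the two adjunctions, show that $I$ and $J$ also respect left and right orthogonals. So they preserve mutation triangles, and the statement persists under transport.
\end{proof}

The $E_x$ are obtained by transport from the bundles $R\otimes U$, so they do not depend on $m$. Every object of $\cD$ has a finite level.

\section{The exceptional collection}\label{sec:collection}
We now let $\Re\tau\to-\infty$ along the axis. Put $\tau=-L+i\theta$, with $\theta$ bounded, and $r=e^{-L/\kappa(e)}$.

\subsection{Near and far vacua}
\begin{lem}\label{lem:near}
There are $C,\delta>0$ such that, for large $L$, every vacuum of level $O(L^2)$ is either \emph{near}, meaning $|x|\le Cr$, or \emph{far}, meaning $\sigma_0\le-\delta L$. For any $C_1$, almost every $\theta$ and all large $L$, no far value lies in the square $B_L=\{|\Re u|,|\Im u|\le C_1r\}$.
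\end{lem}
\begin{proof}
Along a subsequence, $\sigma/L\to\hat\sigma$ and $-\log|\chi_i(x)|/L\to a_i\ge0$. Then $Q(e+\hat\sigma)=\sum a_i\chi_i$ and $a_i\chi_i(\hat\sigma)=0$. So $\hat\sigma$ is the $Q$-orthogonal projection of $-e$ to an intersection of weight hyperplanes. There are finitely many possibilities, and $\hat\sigma_0=-Q(\hat\sigma)$. If $\hat\sigma=0$, the weights with $a_i>0$ span by \eqref{eq:generic}, so $x\to0$. Then $x/r$ is a critical point of $f$ for a parameter that is bounded modulo $2\pi i\Lambda$, and so $x/r$ is bounded.

For a far value, $du/d\tau=-x_0$ has real part at least $\delta L$ and modulus $O(L)$. So the value moves left as $L$ grows, and if it meets $B_L$ it crosses the imaginary axis at height $O(r)$. As $\theta$ varies, the crossings with $L\in[k,k+1]$ lie on $k^{O(1)}$ branches, as one sees by continuing them to the $x_\mu$. On each branch the height of the crossing increases with $\theta$ at rate at least $1$. The excluded $\theta$ have measure exponentially small in $k$, and Borel--Cantelli applies.
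\end{proof}

Fix a general such $\theta$, with $C_1$ so large that the near values lie well inside $B_L$. Call a far value \emph{past} if its level is at most $C_1r$. It stays past as $L$ grows. Since it avoids $B_L$, its object is mutated only by other past objects. A near object is mutated only by near and past objects. The level of any fixed object decreases at rate at least $\delta L$ whenever it lies outside $[-C_1r,C_1r]$. So every object is eventually generated by near and past objects.

\subsection{Thimbles}
Translate each $v_i$ by $\log r$, and put $t_1(x)=i\theta x_0+t^\circ(x')$. Then
\begin{equation}\label{eq:rescale}
\cW_t/r=f+Q^{-1}(t_1-2\pi i\rho-\pi)/2r.
\end{equation}
By the Morse lemma with parameters, around the near vacua this is a non-degenerate quadratic form plus a function $f_r$ on the fibre over $t_1-2\pi i\rho$. As $r\to0$, $f_r\to f$ on compact sets. All thimbles below lie over horizontal rays going to the right.

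\begin{prop}\label{prop:thimble}
Let $L$ be large. If $x$ is near, $\Gamma(E_x)$ is a signed sum of the thimbles of $f_r$ at the orbit of $x$. If $x$ is past, $\Gamma(E_x)=0$.
\end{prop}
\begin{proof}
The proof of Lemma \ref{lem:apriori} also applies to approximate critical points, where $e^{v_i}=\chi_i(x)+O(1)$. So $\cW_t$ satisfies the Palais--Smale condition for the flat metric, locally uniformly in $t$. The groups $H=H_n(Y,\Re\cW_t\gg0)$ form a trivial local system, with the thimbles as a basis. By Picard--Lefschetz theory \cite{AGV}, this basis is transported by our rule, with the normalised Seifert form in place of the Euler form.

Identify $K(\cC)$ with $H$ by $[\Delta(\mu)]\mapsto C_\mu$. Let $\tau\to+\infty$ and put $v_i=w_i+\log\tau$. Then $(\cW_t-\mathrm{const})/\tau$ tends to $\sum(e^{w_i}-\chi_i(e)w_i)$ on compact sets. The thimbles of $e^w-dw$ are the lines $\RR+2\pi ik$, and their Seifert form is $1$ for $k\le k'$ and $0$ otherwise. So the thimble at $x_\mu$ is $C_\mu$. Intersection numbers of vanishing cycles are stable under perturbation, so by Thom--Sebastiani the Seifert form is the Euler form in (O1). Hence, at every general point of the axis, $[IE_x]$ is a signed sum of the thimbles of $\cW_t$ at the orbit of $x$.

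Send each near thimble to the corresponding thimble of $f_r$, and each past thimble to $0$. By the remarks after Lemma \ref{lem:near}, these maps are compatible as $L$ grows and define a homomorphism $H\to H(f)$. We must show that it sends $C_\mu$ to $\Gamma_\mu$. For this we may fix $\mu$ and take $L$ large.

The cycle $C_\mu$ fibres over a translate of $\ft^*_\RR$. Deform this base within a bounded distance of $t-2\pi i\rho$, so that it contains a large real disc centred at that point and the quadratic term has real part at least $2$ outside the disc. Transport the fibres along with it. The critical values of $f$ on these fibres are $O(r)$, so we can keep $\Re f\ge-O(r)$. Modulo $\{\Re\cW_t\ge C_1r\}$, only the part of the base within $O(\sqrt r)$ of the centre survives. There the cycle is the product of $\Gamma_\mu$ with the thimble of the quadratic form in \eqref{eq:rescale}.
\end{proof}

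\subsection{Restriction to $X$}
Each Kempf--Ness stratum of the unstable locus is given by a dominant cocharacter $\beta$ with $\kappa(\beta)<0$. Let $Z$ be the sum of the weight spaces with $\chi_i(\beta)\ge0$. Add to $\beta$ a small positive multiple of $e$, perturb it, and rescale. This gives $\sigma^*=be+m$ as in Theorem \ref{thm:field}, with $b<0$ and the same $Z$. We fix $\epsilon$ small enough for these finitely many $\sigma^*$.

\begin{thm}\label{thm:collection}
For large $L$, the near objects $E_x$ restrict to a full exceptional collection on $X$.
\end{thm}
\begin{proof}
Let $\cA_L\subset\cD$ be generated by the past objects. These categories increase with $L$, and their union $\cA$ consists of the objects whose level tends to $-\infty$.

The near objects form an exceptional collection in $\cD/\cA_L$. When a value becomes past, its height lies outside the range of the near heights. So its object lies on no chain between near objects, and enlarging $\cA_L$ does not change the $\Hom^*$ between them. Otherwise the near objects change in the quotient only by mutations among themselves. Hence they form a full exceptional collection in $\cD/\cA$. It remains to show that $\cA$ is the category $\cD_{us}$ of objects supported on the unstable locus.

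By induction over the strata, $\cD_{us}$ is generated by the $J\Delta_Z(\mu)$. Follow the level $\ell$ of $\Delta_Z(\mu)$ from $(bL_0,L_0)$ to $(-L,0)$, along a segment with general constant imaginary part. Here $L$ is a large fixed multiple of $L_0$. With $y$ as in Lemma \ref{lem:apriori}, the vacuum realising the level satisfies
\[\Psi:=2\ell+Q^{-1}(\Re t)=Q(\xi)+Q^{-1}(y)+O(L\log L),\qquad d\Psi=2Q^{-1}(y,d\Re t).\]
So $(\Psi+CL\log L)^{1/2}$ is $1$-Lipschitz for the metric $Q^{-1}$. By Theorem \ref{thm:field}(3) it starts at $o(L)$. At the end of the segment, therefore,
\[2\ell\le2bL_0L+Q(\sigma^*)L_0^2+o(L^2).\]
As $b<0$, this tends to $-\infty$ if $L/L_0$ is large. Thus $\cD_{us}\subset\cA$.

The level of an object of $\cA$ decreases quadratically in $L$, and a bounded change of $\theta$ changes it by $O(L)$. By Theorem \ref{thm:field}(2), $\cA$ is stable under tensoring with $(\det V)^{\pm1}$. So $\cA/\cD_{us}$ is a thick subcategory of $D^b(X)$ stable under the powers of an ample line bundle, and hence a tensor ideal. If it were non-zero it would contain the structure sheaf of a point \cite{Tho}. But its objects have Chern character zero, by Propositions \ref{prop:thimble} and \ref{prop:mirror}.
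\end{proof}

\section{The Gamma conjecture}\label{sec:gamma}
We now compare this collection with the quantum connection. Let $N=\dim H^*(X)$.

\begin{thm}\label{thm:small}
Let $t\in H^2(X)$ be admissible. List the eigenvalues of $c_1\star_t$, with multiplicity, as $w_1,\dots,w_N$ in order of non-increasing imaginary part. Then there is a full exceptional collection $E_1,\dots,E_N$ with $s_{E_j}\in A_{w_j}$.
\end{thm}
\begin{proof}
By Kirwan surjectivity, and after rescaling $z$ by a positive number, we can write $t$ as $t_1$. Changing $\theta$ rotates the phase, and a small rotation of an admissible phase does not change the spaces $A_w$. So we may assume that $\theta$ is as in \S\ref{sec:collection}, and that distinct critical values of $f$ have distinct imaginary parts.

Take the collection of Theorem \ref{thm:collection}. Its Chern characters are a basis of $H^*(X)$. By Proposition \ref{prop:thimble}, each $\Gamma(E_j)$ is a combination of thimbles at a single critical value $w$ of $f$. Integrals over it are $e^{-w/z}$ times functions of moderate growth, on a sector of opening greater than $\pi$. By Proposition \ref{prop:mirror} with $F=0$, we get $s_{E_j}(\bt(0))\in A_w$. Passing from $\bt(0)$ to $t$ shifts all the $w$ by one constant. Remark \ref{rem:PL} finishes the proof.
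\end{proof}

\begin{thm}\label{thm:big}
The big quantum product converges near $H^2(X)$. There is an admissible point of this neighbourhood, with simple eigenvalues $w_j$, and a full exceptional collection such that $s_{E_j}=y_{w_j}$.
\end{thm}
\begin{proof}
We use Birkhoff factorisation with parameters, as in \cite{Mal}. Fix $t\in(\ft^*)^W$. Let $F$ range over a finite-dimensional subspace of $\CC[\ft]^W$ containing $Q$, generators of this algebra, and lifts $P_1,\dots,P_N$ of a homogeneous basis of $H^*(X)$. Consider
\[f^F(v,x)=f(v)+(t-2\pi i\rho-\pi(v))(x)-F(x)\]
on a large compact subset of $Y\times\ft$. For $F=0$ this is the toric mirror plus a non-degenerate quadratic form. For $F=rQ/2$ and $t=t_1$, eliminating $x$ gives \eqref{eq:rescale}. The classes $\Gamma(E)$ span the anti-invariant part of $H(f)$, which has rank $N$. When $F$ is small and $f^F$ is Morse, this part is spanned by signed sums of thimbles over $N$ free orbits. Let $w_j(F)$ be their critical values.

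Cover a small punctured $z$-disc by narrow sectors. On each, represent a basis of the $\Gamma(E)$, continued to that sector, by compact chains with boundary in $\{\Re(f^0/z)\ge2R_0/|z|\}$, where $R_0$ is large. Let $\Upsilon(z,F)$ be the matrix of integrals of $P_a\omega\,e^{-f^F/z}\,dv\,dx$ over these chains, divided by $z^{\dim(Y\times\ft)/2}$. For small $F$, the matrices of adjacent sectors differ by $O(e^{-R_0/|z|})$. Up to a constant factor and the same error, each Taylor coefficient of $\Upsilon$ in $F$ is that of the matrix $(s_E(\bt(F),z),a_{P_a}(F,z))$.

The function $e^{\sum w_j(F)/z}\det\Upsilon$ is holomorphic in $F$. By stationary phase it is bounded on compact sets of Morse parameters, and so near $F=0$ by the maximum principle. At $F=0$ it tends to a non-zero constant as $z\to0$, by Proposition \ref{prop:mirror}. So it is bounded away from zero for small $F$ and $z$. Hence $\Upsilon^{-1}=O(e^{C/|z|})$, with $C$ independent of $R_0$.

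The transition matrices between sectors are therefore close to the identity. So is the transition, on the boundary of the disc, to the exact matrix at $F=0$. This Riemann--Hilbert problem has a solution $\Psi(z,F)$, holomorphic in $F$, such that:
\begin{itemize}
\item $\Psi(z,0)$ is the matrix of the $s_E(\bt(0),z)$;
\item $\Psi\Upsilon^{-1}$ and its inverse are bounded on each sector;
\item $\Psi(z,F)\Psi(z,0)^{-1}$ is single-valued and tends to $1$ at $z=\infty$.
\end{itemize}
The series $s_E(\bt(F),z)$ has these properties order by order, so by Liouville's theorem it is the Taylor series of $\Psi$. Thus $\mathsf L(\bt(F),z)$ converges, and so does $\bt(F)$, which is read off from its $z^{-1}$ coefficient. As $\bt$ is a submersion, the quantum product converges near $t$.

Now take $t=t_1$, and $F$ general and close to $rQ/2$ for a general small $r$. The $w_j(F)$ have distinct imaginary parts, because invariant polynomials separate orbits. For the collection of Theorem \ref{thm:collection}, Proposition \ref{prop:thimble} gives $s_{E_j}(\bt(F))\in A_{w_j(F)}$. Objects whose values coincide at $rQ/2$ are orthogonal, so they may be reordered. By Remark \ref{rem:PL} the eigenvalues are the $w_j(F)$. They are simple, so the product is semisimple. Finally $\chi(E_j,E_j)=1$ gives $s_{E_j}=\pm y_{w_j}$, and a shift corrects the sign.
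\end{proof}

\section{Proof of path-independence}\label{sec:proof}
We prove Theorem \ref{thm:field} by constructing the field by hand in two regions and extending it by a maximum principle.

We choose constants $K_0,\delta_1,\delta_2,\eta,M,A,K,\epsilon$ in this order. The Latin ones are large and the Greek ones small, each in terms of those before. Then $L\to\infty$. Implied constants do not depend on $\eta$, $K$ or $\epsilon$, except in terms containing $\log L$. Our constructions satisfy (2), so we take $\Im\tau$ bounded.

Put $a=\Re\lambda/L$ and $\fm=(\Re\lambda)m$. For a level $c$, put $\beta=a^2+2\epsilon c/L^2$. We work in the \emph{range}
\[-1\le a\le3,\qquad|\lambda|,|\Re\tau|\le KL,\qquad\beta\le3\eta^2.\]
By \eqref{eq:sigma}, a vacuum in range has $|\xi'|^2+\epsilon\xi_0^2=\beta L^2+O(\epsilon D^2)$. In particular $|\xi'|\le2\eta L$.

Replacing $\Log\chi_i(x)$ by $\Log(-\chi_i(x))$ for some $i$ turns the right side of \eqref{eq:vac} into $t-2\pi i\nu$. We call $\nu$ the \emph{label}. For two vacua $x,\tilde x$, labelled with the same signs and with midpoint $\bar x$,
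\begin{equation}\label{eq:diff}
\tilde u-u=2\pi i(\tilde\nu-\nu)(\bar x)+\sum_i\Big[\chi_i(\bar x)\big(\Log(\pm\chi_i(\tilde x))-\Log(\pm\chi_i(x))\big)-\chi_i(\tilde x-x)\Big].
\end{equation}
Away from the branch cut, each bracket is $O(|\tilde x-x|(1+|\log|\chi_i(\tilde x)/\chi_i(x)||))$.

\subsection{Large $\tau$}
\begin{lem}\label{lem:convex}
For $\Re\tau\ge K_0L$ there is a field in range, over the universal cover of $\lambda\ne0$, whose monodromy about $\lambda=0$ is $\Theta^{\pm2}$. On one sheet over $\Re\lambda\ge0$ its filtration is $F^\Delta_c=\langle\Delta(\mu):\ell_\mu\le c\rangle$.
\end{lem}
\begin{proof}
The vacua are the $x_\mu$. The ratios $|\chi_i(x)/\chi_j(x)|$ are bounded and $\kappa(x')=0$, so $\sigma'=\fm+O(\epsilon)$. Let $\Re\lambda\ge0$, and suppose there is a chain from $\Delta(\mu)$ to $\Delta(\nu)$.

If $k=\deg(\nu-\mu)>0$, then (O1) and \eqref{eq:diff} give $h_\nu-h_\mu\ge(K_0-C)kL>0$. Here we use that $\nu-\mu$ is $O(L/\epsilon)$ on $\ker\kappa$. If $k=0$, then $\nu\in W\mu$ and $\nu-\mu$ is a sum of positive roots. The two values agree at $\lambda=0$, and integrating $du=-dt(x)$ gives
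\begin{equation}\label{eq:orbit}
u_\nu-u_\mu=2\pi i\lambda\,(\nu-\mu)(m)\,(1+O(1/L)).
\end{equation}
So $h_\nu>h_\mu$ if the levels are equal, and always if $|\arg\lambda|<\pi/4$. By Lemma \ref{lem:criterion}, $F^\Delta$ comes from a field. In the same way, the filtration $F^\nabla$ defined by the $\nabla(\mu)$ comes from a field for $\Re\lambda\le0$.

On the negative imaginary axis, \eqref{eq:orbit} shows that $\{\mu:\ell_\mu\le c\}$ meets each orbit in a lower ideal for the dominance order. Over such an ideal, Verma modules and their duals generate the same category, so $F^\Delta=F^\nabla$. On the positive imaginary axis it meets each orbit in an upper ideal $S$. As $w_0S$ is a lower ideal,
\[\Theta^2\langle\Delta(S)\rangle=\Theta\langle\nabla(w_0S)\rangle=\Theta\langle\Delta(w_0S)\rangle=\langle\nabla(S)\rangle.\qedhere\]
\end{proof}

\subsection{Rank one}
In this subsection $\CC^*$ acts on a vector space with positive weights of sum $N$. Let $\cO(k)$ be the equivariant line bundles, and $\mathcal K(c)$ the Koszul complex of the origin with extreme terms $\cO(c\pm N/2)$. Non-zero $\Hom^*$ occur only from $\cO(k)$ to $\cO(k')$ with $k\le k'$, from $\mathcal K(c)$ to $\mathcal K(c')$ with $c\ge c'$, and along
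\[\cO(c+N/2)\to\mathcal K(c)\to\cO(c-N/2).\]

Let $g$ be holomorphic with $g'=1+O(1/L)$ on a box of size comparable to $L$, containing $|\Re y|\le2|\Re s|$, where $s=-g(0)$. Consider the solutions of $y^Ne^{g(y)}=1$, with values $u=-\int_0^y(yg'+N)\,dy$. Their labels $k$ and $c$ are defined by
\[g+N\Log y=-2\pi ik,\qquad g+N\Log(-y)=-2\pi ic.\]
The \emph{distance} of a label is its distance from the \emph{centre} $\Im s/2\pi$.

\begin{lem}\label{lem:rankone}
There is a constant $R_1$ such that, for large $L$, these values have markings depending continuously on $g$, with the following generators in the sense of Lemma \ref{lem:criterion}.
\begin{enumerate}
\item If $\Re s\ge R_1$, take the $\cO(k)$.
\item If $\Re s\le-R_1$, take $\cO(k)$ for the $N$ \emph{small} solutions near $0$, and $\mathcal K(c)$ for the others.
\item One may always take $\mathcal K(c)$ at distance at least $R_1$. Alternatively, one may take $\cO(k)$ at distance at least $R_1\max(1,-\Re s)$. In each case the remaining generators are built from $\cO(k)$ within a constant multiple of that distance.
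\end{enumerate}
\end{lem}
\begin{proof}
First let $g=y-s$. Put $w=1+y/N$, so that $u=-N^2(w^2-1)/2$, and put $s_*=N\log N-N$. The solutions lie on the curve $\Re(y+N\log y)=\Re s$. Along it $du=2\pi iy\,dk$, so on each component the level increases with the distance.

If $\Re s\ge s_*$ the curve is connected, and we take the $\cO(k)$. Equal levels occur only at conjugate solutions, with labels $k<k'$. If $\Re w>0$ their heights are in the right order. If $\Re w\le0$, then $|\Im y|+N|\arg y|>N\pi$, so $k'-k>N$. Modulo lower levels we can then replace $\cO(k')$ by $\mathcal K(k'-N/2)$, which shows that the pair is orthogonal.

If $\Re s<s_*$ the curve consists of an oval in $\Re w>0$, carrying $N$ solutions, and an arc in $\Re w<0$. Take $\cO(k)$ on the oval and $\mathcal K(c)$ on the arc. At $\Re s=s_*$ this gives the same filtration as before. The lowest level on the arc is below the highest level on the oval, so the filtration is also unchanged when a label $k$ jumps by $N$ at the branch cut. These objects form an exceptional collection: first the $\mathcal K(c)$ above the centre, then the $\cO(k)$, then the other $\mathcal K(c)$. At equal levels this is the order of heights, except possibly for $w$ on the oval and $w'$ on the arc, on opposite sides of the real axis. For such a pair the order is right if $|w'|>|w|$, and a chain can exist only if their distances add up to at least $N/2$.

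Suppose that they do, and move both points along the curve, raising their common level to the top of the oval. The sum of the distances grows. At the end $w$ is real and $w'$ is not, so $|w'|>|w|$. It therefore suffices to exclude $w'=-w$ on the way. In that case, taking $\Im w>0$, we have $\Re w=\Re\artanh w$, and the sum of the distances is
\[\frac N2+\frac N\pi\Im(w-\artanh w).\]
Write $\artanh w=p+iq$, so that $p=\Re w$. Then $\Im w/p=\sin2q/\sinh2p<q/p$. So the sum is less than $N/2$, a contradiction.

This gives a field for $g=y-s$. Its collisions are simple zeros of a difference of two values, or ordinary double solutions at $y=-N$. Such collisions, and the triviality of their monodromy, persist under small perturbations. This deals with general $g$ for bounded $\Re s$ and bounded levels. At higher levels the filtration is generated by intervals of $\cO(k)$, whose ends are orthogonal as above. For $|\Re s|$ large, the verification applies directly to $g$, since $dh=2\pi\Re y\,dk$ and the oval has values close to $0$. Part (3) follows from the Koszul resolution.
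\end{proof}

\subsection{Large $\lambda$}
For $\lambda$ of size $L$, the weight hyperplanes are met one at a time as $\Re\tau$ decreases.

\begin{prop}\label{prop:window}
If $|a-1|\le2/3$, the field of Lemma \ref{lem:convex} extends to all $\tau$ in range.
\end{prop}
\begin{proof}
Divide the weights into classes $p=1,2,\dots$ of proportional weights. Let $\gamma_p$ be the primitive vector of class $p$, let $\kappa_p$ be the sum of its weights, and put $N_p=\deg\kappa_p$. Define $b_p$ by $\gamma_p(b_pe+\fm)=0$, and number the classes so that $b_1>b_2>\cdots$. The gaps are $\gtrsim L$. Let $Z_p$ be the $B$-stable subspace on which the coordinates of classes at most $p$ vanish, and put
\[\Delta_p[\nu]=\Delta_{Z_p}\big(\nu+\tfrac12(\kappa_1+\dots+\kappa_p)\big).\]
Let $p\le p'$. By Koszul resolutions and (O1), a non-zero $\Hom^*$ in either direction between a $\Delta_p$ and a $\Delta_{p'}$ forces
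\begin{equation}\label{eq:cone}
\nu_{\rm target}-\nu_{\rm source}\in-\tfrac12\sum_{p<j\le p'}\kappa_j+\NN\{\alpha;\ \gamma_j\ (j>p');\ -\gamma_j\ (j\le p)\}.
\end{equation}
A \emph{$p$-string} is a coset of $\ZZ\gamma_p$. The $\Delta_{p-1}[\nu]$ in a $p$-string generate a copy of the rank one category for the weights of class $p$. In it, $\Delta_{p-1}$ plays the role of $\cO$ and $\Delta_p$ that of $\mathcal K$.

\emph{The vacua.} By \eqref{eq:sigma}, at most one class has $|\gamma_p(\sigma)|\ll L$. Near that hyperplane, fix a $p$-string and solve the tangential part of \eqref{eq:vac} by contraction. What remains is the rank one problem, with $y$ a positive multiple of $\gamma_p(x)$. Up to $O(\log L)$, $\Re s$ is a positive multiple of $\Re\tau-b_p$. The values agree with those of rank one up to translation and a positive factor. The centre of a string has degree $O(\eta L)$, and is a Lipschitz function of the string up to $O(1)$. Away from the hyperplanes, contraction gives one vacuum for each label.

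Let $q$ be the number of $p$ with $b_p>\Re\tau+\delta_1L$. Call $\tau$ \emph{transitional} if $\zeta:=\Re\tau-b_{q+1}$ has $|\zeta|\le\delta_1L$. The vacua in range fall into the following \emph{blocks}.
\begin{itemize}
\item Type $p\le q$: the small solutions of a $p$-string, with objects $\Delta_{p-1}[\nu]$.
\item Type $q+1$, if $\tau$ is not transitional: a single vacuum, with object $\Delta_q[\nu]$.
\item Type $q+1$, if $\tau$ is transitional: all solutions of a $(q+1)$-string, with the objects of Lemma \ref{lem:rankone}. We call these vacua transitional.
\end{itemize}
The \emph{position} $b$ of a block is $\Re\tau$ in the second case, and otherwise $b_p$, where $p$ is its type. The descriptions agree at $|\zeta|=\delta_1L$, and give $F^\Delta$ for large $\Re\tau$. We verify the hypothesis of Lemma \ref{lem:criterion} in three steps. The first two are modelled on the window lifts of \cite{HL}.

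\emph{Step 1: sliding along strings.} Put $U(\nu)=-\frac12Q^{-1}(t-2\pi i\nu)$, and let $U_p(\nu)$ be the critical value of $U$ on the line $\nu+\CC\gamma_p$. Up to $O(L\log L)$, a small solution of a $p$-string has value $U_p(\nu)$, and every other vacuum has value $U(\nu)$. For $|\deg\nu|\le2\delta_2D$,
\begin{equation}\label{eq:gap}
U_p(\nu)-U(\nu)=\tfrac12\big(\Re\tau-b_p-2\pi i\deg\nu+iO(\eta L)\big)^2+O(\epsilon D^2),
\end{equation}
where the term $O(\eta L)$ is real. Hence $\Re U_1>\dots>\Re U_q>\Re U$, with gaps $\gtrsim L^2$. In the transitional case there is also such a gap from $\Re U_q$ down to $\Re U_{q+1}$.

It follows that for $p\le q$ and such $\nu$, the object $\Delta_p[\nu]$ is generated by objects whose level is below $\Re U_p(\nu)$ by $\gtrsim L^2$. This is clear for $p=q$. For $p<q$, it is generated by the type $p+1$ objects of its $(p+1)$-string, together with the $\Delta_{p+1}[\nu']$ for $\nu'$ between $\nu$ and the centre. Descending induction applies.

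Now choose $d\in\frac14+\frac12\ZZ$ with $|d|\le\delta_2D$. Each object of type $p\le q$ can be replaced by a complex of $\Delta_{p-1}[\nu]$ in the same string with $|\deg\nu-d|<N_p/2$. By what we have just shown, this changes it only by objects of lower level.

\emph{Step 2: ordering the blocks.} The function
\[H_d=b(\deg\nu-d)+\nu(\fm)\]
is constant on each block. We claim that, after sliding, a non-zero $\Hom^*$ between different blocks raises $H_d$ by $\gtrsim L(1+|\nu_{\rm target}-\nu_{\rm source}|)$. In the transitional case the norm is taken modulo $\gamma_{q+1}$, and the constant does not depend on $\delta_1$.

Let the types be $p\le p'$, and let $b'$ be the position of type $p'$. Evaluate \eqref{eq:cone}, for $\Delta_{p-1}$ and $\Delta_{p'-1}$, at $b'e+\fm$. Each generator of the cone contributes $\gtrsim L$, except $\gamma_{p'}$ when $b'=b_{p'}$. If $p'\le q$, the multiplicity of $\gamma_{p'}$ is controlled by the others, since both degrees are $d+O(1)$. If $p<p'$, the half-sum contributes at least $\frac12N_p(b_p-b')$. The change in $H_d$ differs from this evaluation by $\pm(b_p-b')(\deg\nu-d)$, where $\nu$ is the label of type $p$. This is at most $(\frac12N_p-\frac14)(b_p-b')$ in size, and the claim follows.

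So no chain returns to a block that it has left. Within a block the hypothesis of Lemma \ref{lem:criterion} therefore follows from rank one. It remains to show that a chain from $x$ to $\tilde x$, in different blocks, forces $\tilde h>h$. We may assume that there is a chain for every choice of $d$ and of generators, since otherwise $\Hom^*$ vanishes in the quotient.

\emph{Step 3: heights.} Write $H_0(\tilde x)-H_0(x)=\varsigma L$. By \eqref{eq:gap}, every height is
\begin{equation}\label{eq:height}
2\pi H_0+\mathrm{const}+O(\eta DL),
\end{equation}
with an extra term $2\pi\zeta\deg\nu$ for transitional vacua. If the types differ, taking $d$ near $\pm\delta_2D$ gives $\varsigma\gtrsim\delta_2D$. This settles different types when neither vacuum is transitional. If they have the same type and are not transitional, then $\varsigma\gtrsim|\tilde\nu-\nu|$. In that case \eqref{eq:sigma} and \eqref{eq:diff} give
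\[\tilde h-h=2\pi\varsigma L+O\big(\varsigma(\epsilon D+\log^2L)\big)>0.\]

Finally suppose that at least one vacuum is transitional. Then $D\asymp L$ and $\varsigma\gtrsim1$, and the constants below do not depend on $\delta_1$. Let $k=\deg(\tilde\nu-\nu)$. We have
\begin{equation}\label{eq:trans}
\tilde h-h=2\pi\varsigma L+2\pi\zeta k+O(\delta_1\varsigma L+|k|\log L).
\end{equation}
For different types this follows from \eqref{eq:height}. For the same type it follows from \eqref{eq:diff}, since solutions that are not small have $\sigma=(\Re\tau)e+\fm+O(\log L)$. A small solution is first replaced by a solution at the centre of its arc, which changes the height by $O(\delta_1L)$.

If both vacua are transitional, take $d$ at the centre of the string of $x$; otherwise take $d=\frac14$. Call an object \emph{central} if it has type at most $q$ or lies within $O(1)$ of the centre of its string. By Step 2, the central objects on a chain have degree $d+O(\varsigma)$.

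Use the generators $\mathcal K(c)$ for the other objects. By \eqref{eq:cone}, a step between two of these raises the degree by at most $C/L$ times the rise in $H_d$. The same holds up to $O(1)$ when one end is central. Apply this to the parts of the chain before the first central object and after the last. It gives $k\le C\varsigma$. Using the generators $\cO(k)$ instead gives $k\ge-C\varsigma$ if $\zeta\ge L^{1/4}$, and $k\ge-C(\varsigma+L^{1/4})$ if $|\zeta|\le L^{1/4}$, by Lemma \ref{lem:rankone}(3). For every $\zeta$, then, \eqref{eq:trans} is at least $(2\pi-C\delta_1)\varsigma L>0$.
\end{proof}

\subsection{The maximum principle}
We can now prove Theorem \ref{thm:field}.
\begin{proof}
Put $\psi=-(a-1)^2-\beta/\eta^2$ and
\[\Phi(\tau,\lambda,c)=\frac{\Re\tau}L+\frac1{4K}\Big(\frac{\Re\tau}L\Big)^2+A(e^{M\psi}-e^{-2M})+\Re\frac{\lambda^2}{L^2}.\]
Let $\varphi_0=2K_0+10$. For $\varphi\ge\varphi_0$, let $\Omega_\varphi(\lambda)$ be the set of $(\tau,c)$ in range such that $\psi>-2$ and either $\Phi>\varphi$ or $\Re\tau>K_0L$. Take $M=8(1+\eta^{-2})$. Choose $A$ so that, for $|\lambda|\le\eta L/10$,
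\begin{equation}\label{eq:target}
\Omega_{\varphi_0}(\lambda)\supset\{|\Re\tau|\le3K_0L,\ c\le L^2\}.
\end{equation}

At a vacuum $\psi\le1$. So for large $K$, the vacua with $\Re\tau\le K_0L$ and $\Phi\ge\varphi_0$ form a compact set modulo the period in $\Im\tau$. This set lies in the interior of the range and in $\psi>-2$. The function $\Phi$ decreases with $c$. Along a value it increases strictly with $\Re\tau$, because $\partial\ell/\partial\Re\tau=-\sigma_0=O(KL)$ and $\epsilon$ is small. For $\Re\tau>K_0L$, levels decrease with $\Re\tau$. So as $\Re\tau$ decreases, values can leave $\Omega_\varphi(\lambda)$ but cannot enter it. The marking of Lemma \ref{lem:convex} can therefore be transported to the left along any horizontal line that avoids the collisions in $\Omega_\varphi(\lambda)$.

Call a collision \emph{good} if the local braid of the colliding values fixes the marking transported to it from just above. The braids of different collisions over one $\tau$ act on disjoint blocks. So the horizontal transports form a field on $\Omega_\varphi(\lambda)$ exactly when all collisions in it are good. Let $\varphi(\lambda)$ be the least such $\varphi\ge\varphi_0$. This is a single-valued function of $\lambda$, because the monodromy in Lemma \ref{lem:convex} is an autoequivalence. It is bounded, and it equals $\varphi_0$ outside a compact set. By Proposition \ref{prop:window} it also equals $\varphi_0$ for $|a-1|\le2/3$.

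The collisions form an analytic curve. Outside a finite set $\Sigma\ni0$ of values of $\lambda$, the relevant ones are holomorphic branches $(\tau(\lambda),u(\lambda))$ of locally constant topological type. Fix $\lambda_0\notin\Sigma$. Whether a collision is good is decided by transport along one path, and this is unchanged when $\lambda$ moves slightly. That path may cease to be the one from just above, but it differs from it only by loops around collisions with larger $\Phi$. By descending induction on $\Phi$, every collision with $\Phi\ge\varphi(\lambda_0)$ stays good, or stays bad, near $\lambda_0$. So near $\lambda_0$, $\varphi$ is the maximum of $\varphi_0$ and the restrictions of $\Phi$ to finitely many branches.

On a branch, $\Re u$ is harmonic. The Laplacian of $\Phi$ in the variable $\lambda/L$ is therefore
\[\frac1{2K}\Big|\frac{d\tau}{d\lambda}\Big|^2+AMe^{M\psi}\big(M|\nabla\psi|^2-2-2\eta^{-2}\big).\]
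From $du=-x_0\,d\tau-\langle m,x'\rangle\,d\lambda/\epsilon$ and \eqref{eq:sigma} we get
\[\partial_a\psi=-2(a-1)+\eta^{-2}\,O\big(\epsilon K+\sqrt\epsilon\,|d\tau/d\lambda|\big).\]
Let $|a-1|>1/2$. If $|d\tau/d\lambda|\le\epsilon^{-1/4}$, then $|\nabla\psi|\ge1/2$ and the second term of the Laplacian is non-negative. Otherwise the first term dominates. So $\varphi$ is subharmonic on $\CC\setminus\Sigma$. Being bounded, it is constant, and $\varphi=\varphi_0$.

Thus the field exists on the region \eqref{eq:target}. The fields for $L$ and for $L'\in[L,2L]$ both equal $F^\Delta$ for $2K_0L\le\Re\tau\le3K_0L$, and both are given by horizontal transport. So they agree. Letting $L\to\infty$ gives a field on the whole $\tau$-plane, which for the same reason agrees with that of Proposition \ref{prop:window}.

Properties (1) and (2) follow from the proof of Lemma \ref{lem:convex}. For (3), take $K>|b|+1$, and $\delta_1$ so small that $\tau=bL+O(1)$ is not transitional. Then $\Delta_Z(\mu)$ is the generator attached to a vacuum $x=L\sigma^*+O(\log L)$, whose level is as stated.
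\end{proof}

\end{document}
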